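\documentclass[12pt]{amsart}
\usepackage{fullpage}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{corollary}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\def\C{\mathbb{C}}
\def\D{\mathbb{D}}
\def\H{\mathbb{H}}
\def\R{\mathbb{R}}
\def\eps{\varepsilon}
\def\Car{\mathrm{Car}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}

\title[Driving functions of quasi-arcs]{Driving functions of quasi-arcs, $p$-Weil--Petersson curves and Bishop--Jones curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Which driving functions of the chordal Loewner equation produce quasislits? Marshall and Rohde showed that $1/2$-H\"older continuity is necessary, and that it is sufficient when the norm is small. We give an explicit necessary and sufficient condition. We then characterize the driving functions of $p$-Weil--Petersson curves for all $1<p<\infty$, extending Wang's theorem for $p=2$, and those of Bishop--Jones curves. This yields an analogue of the Marshall--Rohde theorem for chord-arc curves. Following an idea of Tran, the proofs multiply the driving function by a complex parameter.
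\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

Let $\lambda:[0,\infty)\to\R$ be continuous with $\lambda(0)=0$. The Loewner equation in the upper half-plane $\H$ reads
\begin{equation}\label{e:LE}
\partial_t g_t(z)=\frac{2}{g_t(z)-\lambda(t)},\qquad g_0(z)=z .
\end{equation}
The function $\lambda$ \emph{generates} a curve $\gamma$ if, for every $t$, the domain of $g_t$ is the unbounded component of $\H\setminus\gamma[0,t]$. By \cite[Theorem 4.1]{RS}, this happens whenever
\begin{equation}\label{e:trace}
\gamma(t)=\lim_{y\to0^+}g_t^{-1}(\lambda(t)+iy)
\end{equation}
exists and is continuous in $t$. As in \cite{RW,Wa}, we complete $\gamma$ to a curve through $\infty$ by setting
\[
\Gamma(t)=\gamma(t)^2\quad(t\ge0),\qquad \Gamma(t)=-4t\quad\text{and}\quad\lambda(t)=0\quad(t\le0).
\]
We call $\gamma$ a \emph{quasislit} if $\Gamma$ is injective and $\Gamma(\R)=F(\R)$ for a quasiconformal homeomorphism $F$ of $\C$. Equivalently, $\gamma$ is a quasi-arc from $0$ to $\infty$ contained in a cone $\{|\re z|\le\theta\im z\}$.

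The problem of reading the geometry of $\gamma$ from $\lambda$ goes back to Kufarev \cite{Ku}, who found that a continuous driving function need not generate a slit. Marshall and Rohde \cite{MR} proved that the driving function of a quasislit satisfies
\[
\|\lambda\|_{1/2}:=\sup_{s<t}\frac{|\lambda(t)-\lambda(s)|}{\sqrt{t-s}}<\infty,
\]
and that every function of small norm generates a quasislit. Lind \cite{Li} found the sharp bound $\|\lambda\|_{1/2}<4$; see also \cite{RTZ}. Beyond this bound the norm does not decide the matter. The function $k\sqrt t$ generates a ray for every $k$, whereas the curve generated by $k(1-\sqrt{(1-t)_+})$ hits $\R$ when $k\ge4$ \cite{KNK}. This leaves the following question: exactly which functions generate quasislits?

The same question arises for the standard subclasses of quasicircles. Write $\mu$ for the complex dilatation of $F$, and $B(J)=J\times[-|J|,|J|]$ for an interval $J$. A quasicircle is a \emph{$p$-Weil--Petersson curve}, respectively a \emph{Bishop--Jones curve}, if $F$ can be chosen so that
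\begin{equation}\label{e:classes}
\int_\C\frac{|\mu|^p}{y^2}\,dx\,dy<\infty,\qquad\text{respectively}\qquad
\sup_J\frac1{|J|}\int_{B(J)}\frac{|\mu|^2}{|y|}\,dx\,dy<\infty .
\end{equation}
These are the curves of the $p$-integrable Teichm\"uller space (see \cite{WM1,WM2}) and of the BMO Teichm\"uller space \cite{AZ,BJ}. The second class contains all \emph{chord-arc} curves, that is, those on which the length of each arc is at most a constant times its chord \cite{Se,AZ}.

Wang \cite{Wa} proved, by means of an exact identity, that $\Gamma$ is $2$-Weil--Petersson if and only if $\int\lambda'^2<\infty$. For smoother curves, $\gamma$ has half a derivative more than $\lambda$ on the H\"older scale, up to borderline cases \cite{Wo,LT,RW}. Sufficient conditions for rectifiability are given in \cite{RTZ,FS}, and formulas for the variation of $\lambda$ under quasiconformal deformations in \cite{SW,HJ}. We know of no earlier description of the driving functions for $p\ne2$, or for Bishop--Jones curves.

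This paper answers these questions. Let $\mathcal M(s,t)$ be the set of absolutely continuous nondecreasing functions $m$ on $[s,t]$ with $m(s)=0$ and $m(t)=1$. We say that $\lambda$ satisfies \emph{condition} (Q) with constant $c>0$ if, for all $0\le s<t$ and for each choice of sign, there is $m\in\mathcal M(s,t)$ such that
\begin{equation}\tag{Q}
\pm\Big(\lambda(t)-\int_s^t\lambda\,dm\Big)\le\int_s^t\sqrt{8\,m(r)m'(r)}\,dr-c\sqrt{t-s}.
\end{equation}

\begin{thm}\label{t:quasi}
The function $\lambda$ generates a quasislit if and only if $\|\lambda\|_{1/2}<\infty$ and {\rm(Q)} holds for some $c>0$.
\end{thm}

\begin{corollary}\label{c:star}
The driving functions of quasislits form an open set for the norm $\|\cdot\|_{1/2}$. If $\lambda$ generates a quasislit, then so does $v\lambda$ for every $v\in[-1,1]$.
\end{corollary}

For the second theorem, put
\[
\|\lambda\|_*^2=\sup_I\frac1{|I|}\int_I\int_I\frac{|\lambda(t)-\lambda(s)|^2}{|t-s|^2}\,ds\,dt .
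\]
This is finite exactly when the half-order derivative of $\lambda$ belongs to BMO \cite{St}.

\begin{thm}\label{t:classes}\leavevmode
\begin{enumerate}[(i)]
\item Let $1<p<\infty$. Then $\lambda$ generates a curve for which $\Gamma$ is $p$-Weil--Petersson if and only if $\lambda$ belongs to the Besov space $\dot B^{1/2+1/p}_{p,p}(\R)$, that is,
\begin{equation}\label{e:Bp}
\int_0^\infty\!\!\int_\R\frac{|\lambda(t+h)-2\lambda(t)+\lambda(t-h)|^p}{h^{2+p/2}}\,dt\,dh<\infty .
\end{equation}
\item The function $\lambda$ generates a curve for which $\Gamma$ is Bishop--Jones if and only if $\|\lambda\|_*<\infty$ and {\rm(Q)} holds for some $c>0$.
\end{enumerate}
In both cases the map $F$ in \eqref{e:classes} can be chosen with $F(t)=\Gamma(t)$ for all $t\in\R$.
\end{thm}

\begin{corollary}\label{c:chord}
If $\Gamma$ is a chord-arc curve, then $\|\lambda\|_*<\infty$. Conversely, there is $\sigma_0>0$ such that every $\lambda$ with $\|\lambda\|_*<\sigma_0$ generates a curve for which $\Gamma$ is chord-arc.
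\end{corollary}

\begin{remark}\label{r:test}
For $s\le s'<t$, the test function $m(r)=\sqrt{(r-s')_+/(t-s')}$ gives $\int\sqrt{8mm'}=2\sqrt{t-s'}$. So the inequality in (Q) holds with $c=\sqrt{(t-s')/(t-s)}$ as soon as $\osc_{[s',t]}\lambda\le\sqrt{t-s'}$.

Lind's constant comes from another test function. Let $t-s=1$, $u=t-r$, $A=\delta^{-1/2}-1$ and $m=\min\{1,(u^{-1/2}-1)/A\}$. The left side of (Q) is at most $\|\lambda\|_{1/2}\log(1/\delta)/(2A)$, while $\int\sqrt{8mm'}=(2\log(1/\delta)-O(1))/A$. Taking $\delta$ small gives (Q) whenever $\|\lambda\|_{1/2}<4$.
\end{remark}

\begin{remark}
The second assertion of Corollary \ref{c:star} is false if ``quasislit'' is replaced by ``curve'' \cite{LMR}. Smallness cannot be dropped from Corollary \ref{c:chord}, as $5(1-\sqrt{(1-t)_+})$ shows. We do not decide which functions with large $\|\lambda\|_*$ give chord-arc curves.
\end{remark}

We now describe the method. Its starting point is due to Tran \cite{Tr}. He showed that if $\|\lambda\|_{1/2}$ is small, then the curves driven by the complex multiples $\zeta\lambda$, $|\zeta|<1$, form a holomorphic motion. His proof compares the backward flow with the flow of the zero function through a Gronwall-type lemma. Quasiconformality then comes from the following result.

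\begin{thm}[\cite{MSS,Sl}]\label{t:MSS}
Let $U\ni0$ be a bounded simply connected domain. Let $\Phi:U\times\R\to\C$ be holomorphic in the first variable and injective in the second, with $\Phi(0,x)=x$. Then $\Phi(\zeta,\cdot)$ extends to a $K$-quasiconformal homeomorphism of $\C$, where $K$ depends only on $U$ and $\zeta$.
\end{thm}

We use Tran's idea twice. First, we compare with the flow of a possibly large real driving function. Condition (Q) is preserved along the segment $[-\lambda,\lambda]$, so the motion continues over a neighborhood of $[-1,1]$. This proves Theorem \ref{t:quasi}. Second, at scales where $\lambda$ oscillates little, we multiply it by a \emph{large} complex number. Cauchy's estimates then show that, locally and up to an affine map, $\Gamma$ is given by the half-order integral of $\lambda$, with an almost quadratic error. Theorem \ref{t:classes} follows by summing over locations and scales, in the spirit of the $\beta$-number estimates of \cite{BJ,Bi}.

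Section \ref{s:lemma} contains the comparison lemma, and Section \ref{s:quasi} the proof of Theorem \ref{t:quasi}. The linearization is carried out in Section \ref{s:linear}. Theorem \ref{t:classes} is proved in Section \ref{s:classes}. We write $A\lesssim B$ for $A\le CB$, and $A\asymp B$ when also $B\lesssim A$.

\section{A lemma}\label{s:lemma}

Let $\lambda$ be a continuous complex-valued function on an interval. A \emph{$\lambda$-solution} is a continuous function $Z=X+iY$ with values in $\H$ such that
\begin{equation}\label{e:Z}
\frac{d}{dr}\big(Z(r)+\lambda(r)\big)=\frac2{Z(r)} .
\end{equation}
Adding a constant to $\lambda$ does not change the solutions. We usually solve \eqref{e:Z} backward in time, and a dot denotes $-d/dr$. If $\lambda$ is real, then $\dot Y/Y=2/|Z|^2$, so backward solutions exist wherever $\lambda$ is defined.

The next lemma replaces \cite[Lemma 2.1]{Tr}, which has its origin in \cite{Wo}. There the linearized equation is contracting. Here it may expand, but it does so more slowly than $Y$.

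\begin{lemma}\label{l:compare}
Let $\theta\ge0$, $\kappa=1/(5(1+\theta^2))$ and $0<\eps\le\kappa^2/2$. Let $\lambda$ be real, and let $Z$ be a $\lambda$-solution on $[r_0,r_1]$ with $|X|\le\theta Y$. Suppose that $\eta$ is continuous and complex-valued, that $w\in\C$, and that
\[
\eta(r_1)=0,\qquad|\eta|\le\eps Y,\qquad|w-Z(r_1)|\le\eps Y(r_1).
\]
Then the $(\lambda+\eta)$-solution $W$ with $W(r_1)=w$ exists on $[r_0,r_1]$, and
\[
|W-Z|\le\frac{2\eps}{\kappa}Y\le\frac Y5,\qquad|\partial_wW(r)|\le\Big(\frac{Y(r)}{Y(r_1)}\Big)^{1-2\kappa}.
\]
\end{lemma}

\begin{proof}
We have $\re(|Z|^2/Z^2)\le1-10\kappa$. If $|W_j-Z|\le\kappa Y$ for $j=1,2$, then $|Z^2/(W_1W_2)-1|\le(1-\kappa)^{-2}-1\le3\kappa$. Hence
\begin{equation}\label{e:P}
\re\frac2{W_1W_2}\le(1-2\kappa)\frac{\dot Y}Y,\qquad\Big|\frac2{W_1W_2}\Big|\le2\frac{\dot Y}Y .
\end{equation}
Work on the maximal interval ending at $r_1$ on which $|W-Z|\le\kappa Y$. The function $E=W+\eta-Z$ satisfies $\dot E=\frac2{ZW}(E-\eta)$. By \eqref{e:P}, the quotient $e=|E|/Y$ satisfies
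\[
\dot e\le(2\eps-2\kappa e)\,\dot Y/Y\quad\text{a.e.},\qquad e(r_1)\le\eps .
\]
Thus $e\le\eps/\kappa$, and $|W-Z|\le(1+1/\kappa)\eps Y<2\eps Y/\kappa\le\kappa Y$. The maximal interval is therefore $[r_0,r_1]$. Finally, $V=\partial_wW$ solves $\dot V=2V/W^2$ with $V(r_1)=1$, and \eqref{e:P} gives the last estimate.
\end{proof}

\section{Driving functions of quasislits}\label{s:quasi}

The proof of Theorem \ref{t:quasi} has the following steps.
\begin{enumerate}[(i)]
\item The driving function of a quasislit is $1/2$-H\"older and satisfies (Q).
\item Under these two conditions, backward solutions started on $i\R^+$ stay in a cone.
\item The limit \eqref{e:trace} exists for $\zeta\lambda$ when $\zeta$ is near $[-1,1]$.
\item These limits form a holomorphic motion.
\end{enumerate}
Step (i) follows the welding argument of \cite{MR,Li}. The use of a cone condition to construct a real trace comes from \cite{RTZ}. The link with (Q) is the inequality
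\begin{equation}\label{e:AMGM}
m'X+\frac{2m}X\ge\sqrt{8mm'}\qquad(X>0),
\end{equation}
in which equality holds when $m'=2m/X^2$. This is an instance of Bellman's quasilinearization \cite{Be}.

Throughout, put $f_r(z)=g_r^{-1}(z+\lambda(r))^2$ for $r\ge0$ and $f_r(z)=z^2-4r$ for $r\le0$. Each $f_r$ is univalent in $\H$, and $f_r(Z(r))$ is constant along every $\lambda$-solution.

\subsection{Necessity of the condition}\label{s:nec}

Let $\Gamma(\R)=F(\R)$, where $F$ is $K$-quasiconformal. After replacing $F(z)$ by $F(-z)$ if needed, $\xi=F^{-1}\circ\Gamma$ is increasing. The map $f_r$ sends $\H$ onto $\C\setminus\Gamma(-\infty,r]$, so
\begin{equation}\label{e:G}
G_r(z)=f_r^{-1}\big(F(\xi(r)-z^2)\big)
\end{equation}
is a $K$-quasiconformal self-map of $\H$ fixing $0$ and $\infty$. Extend it to $\C$ by reflection.

Fix $s\in\R$. For $r>s$, the two preimages of $\Gamma(s)$ under $f_r$ are
\begin{equation}\label{e:Xpm}
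X_\pm(r)=G_r\big(\pm\sqrt{\xi(r)-\xi(s)}\big),\qquad X_-<0<X_+ .
\end{equation}
As for any slit, they satisfy $(X_\pm+\lambda)'=2/X_\pm$ and tend to $0$ as $r\downarrow s$; see \cite[Chapter 4]{La}. Quasisymmetry of $G_r$ gives $X_+\asymp|X_-|$. Therefore $(X_+-X_-)'\asymp1/(X_+-X_-)$, and
\begin{equation}\label{e:width}
X_+(r)\asymp|X_-(r)|\asymp\sqrt{r-s},
\end{equation}
with constants depending only on $K$. Both $\lambda(s)$ and $\lambda(r)$ lie between $\lambda(r)+X_-(r)$ and $\lambda(r)+X_+(r)$. Hence $\|\lambda\|_{1/2}<\infty$.

Given $t>s$, let $m(r)=\exp(-\int_r^t2X_+^{-2})$. By \eqref{e:width}, $m(s^+)=0$, so $m\in\mathcal M(s,t)$. The equality case of \eqref{e:AMGM} gives $(m(X_++\lambda))'=m'\lambda+\sqrt{8mm'}$. Integrating,
\[
\lambda(t)-\int_s^t\lambda\,dm=\int_s^t\sqrt{8mm'}\,dr-X_+(t).
\]
By \eqref{e:width}, this is (Q) with the sign $+$. The other sign is obtained from $X_-$.

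\subsection{The backward flow stays in a cone}

For the rest of this section, assume that $\|\lambda\|_{1/2}\le\sigma$, where $\sigma\ge1$, and that (Q) holds with constant $c$.

\begin{lemma}\label{l:cone}
For every $v\in[-1,1]$, the function $v\lambda$ satisfies {\rm(Q)} with constant $\min(1,c/\sigma)$. There is $\theta=\theta(\sigma,c)$ such that, for all such $v$, all $t\in\R$ and all $y>0$, the $v\lambda$-solution with $Z(t)=iy$ satisfies $|X|\le\theta Y$ on $(-\infty,t]$.
\end{lemma}

\begin{proof}
For $|v|\ge1/\sigma$, multiply (Q) by $|v|$. For $|v|\le1/\sigma$, use Remark \ref{r:test} with $s'=s$. This proves the first claim and reduces the second to $v=1$.

At negative times $Z^2$ moves horizontally to the left as $r$ decreases, so $|X|/Y$ does not grow. By symmetry, it is thus enough to rule out $X(s)>\theta Y(s)$ for some $0\le s<t$. Suppose this happens. The hypotheses are invariant under the scaling $\lambda\mapsto a\lambda(\cdot/a^2)$, so we may assume that $X(s)=1$. Then $Y\le1/\theta$ on $[s,t]$.

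Put $c_1=c/(2(\sigma+1+c))$. Since $X(t)=0$, there is a first $T\in(s,t)$ with $X(T)=c_1(1+\sqrt{T-s})$. On $[s,T]$ we have
\[
(X+\lambda)'=\frac{2X}{X^2+Y^2}\ge\frac2X-\frac{2Y^2}{X^3},\qquad
\int_s^T\frac{2Y^2}{X^3}\,dr\le\frac2{\theta^2c_1^3}\int_0^\infty\frac{du}{(1+\sqrt u)^3}<c_1,
\]
provided $\theta$ is large. Take $m\in\mathcal M(s,T)$ from (Q) with the sign $+$. By \eqref{e:AMGM},
\[
\big(m(X+\lambda)\big)'\ge m'\lambda+\sqrt{8mm'}-2Y^2/X^3 .
\]
Integration gives $X(T)>c\sqrt{T-s}-c_1$. Since $X+\lambda$ increases, we also have $X(T)\ge1-\sigma\sqrt{T-s}$. Average these two bounds with weights proportional to $\sigma+1$ and $c$. The result is $X(T)>2c_1(1+\sqrt{T-s})-c_1$, which contradicts the choice of $T$.
\end{proof}

For these solutions $-(Y^2)'=4Y^2/|Z|^2$, and hence
\begin{equation}\label{e:Y}
y^2+\frac{4(t-r)}{1+\theta^2}\le Y(r)^2\le y^2+4(t-r).
\end{equation}

\subsection{Existence of the trace for complex multiples}

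Let $\kappa$ be the constant of Lemma \ref{l:compare} for this $\theta$, and put
\[
U=\Big\{\zeta\in\C:\dist(\zeta,[-1,1])<\frac{\kappa^2}{\sigma\sqrt{1+\theta^2}}\Big\}.
\]
Let $\zeta\in U$, and let $v$ be the nearest point of $[-1,1]$. Fix $t$ and $y$, and let $Z$ be the $v\lambda$-solution with $Z(t)=iy$. By \eqref{e:Y}, the function $\eta=(\zeta-v)(\lambda-\lambda(t))$ satisfies $|\eta|\le\kappa^2Y/2$. By Lemma \ref{l:compare}, the $\zeta\lambda$-solution $W$ with $W(t)=iy$ exists on $(-\infty,t]$, and
\[
|W-Z|\le Y/5,\qquad|\partial_yW(r)|\le\big(y^2+4(t-r)\big)^{1/2-\kappa}\,y^{2\kappa-1}.
\]
It is holomorphic in $\zeta$, by the dependence of solutions on parameters. The last bound is integrable at $y=0$. So, as $y\to0^+$, $W(r)$ converges uniformly for $\zeta\in U$ and bounded $t-r$. Call the limit $Z^\zeta_r(t)$. It is holomorphic in $\zeta$, it is a $\zeta\lambda$-solution for $r<t$, and
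\begin{equation}\label{e:sing}
|Z_r^\zeta(t)|\asymp\im Z_r^\zeta(t)\asymp\sqrt{t-r}.
\end{equation}
Define $\Gamma^\zeta(t)=Z^\zeta_0(t)^2$ for $t\ge0$ and $\Gamma^\zeta(t)=-4t$ for $t\le0$.

\subsection{Proof of Theorem \ref{t:quasi} and Corollary \ref{c:star}}

Necessity was shown in Section \ref{s:nec}. For sufficiency, we check that $\Gamma^\zeta$ is injective. For $t>0$ we have $Z_0^\zeta(t)\in\H$, so $\Gamma^\zeta(t)\notin[0,\infty)$. Suppose that $0<t_1<t_2$ and $Z^\zeta_0(t_1)=Z_0^\zeta(t_2)$. By uniqueness for \eqref{e:Z}, the two solutions agree on $[0,t_1)$. Letting $r\uparrow t_1$ gives $Z^\zeta_{t_1}(t_2)=0$, contrary to \eqref{e:sing}.

Since $\Gamma^0(t)=-4t$, Theorem \ref{t:MSS} applies to $\Phi(\zeta,x)=\Gamma^\zeta(-x/4)$. Thus $\Gamma^1$ is the restriction to $\R$ of a quasiconformal map. In particular $Z^1_0(t)$ is continuous in $t$. It is the limit in \eqref{e:trace}, so $\lambda$ generates a quasislit with $\Gamma=\Gamma^1$.

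Adding a real function $\eta$ to $\lambda$ changes the left side of (Q) by at most $\|\eta\|_{1/2}\sqrt{t-s}$. This gives the openness in Corollary \ref{c:star}. The other assertion follows from Lemma \ref{l:cone}. \qed

\begin{remark}\label{r:qs}
The proof shows that the parametrization $t\mapsto\Gamma(t)$ itself extends to a $K$-quasiconformal map of $\C$, with $K=K(\sigma,c)$. In particular it is quasisymmetric, and so is the function $\xi$ of Section \ref{s:nec}.
\end{remark}

\section{Linearization of the Loewner equation}\label{s:linear}

We keep the assumptions $\|\lambda\|_{1/2}\le\sigma$ and (Q). Let
\[
H(t)=\int_{-\infty}^t\frac{\lambda(v)}{\sqrt{t-v}}\,dv
\]
be the half-order integral of $\lambda$, up to a constant factor. For $I=[a,b]$, $t\in I$ and a function $\phi$ on $I$, write
\[
D_I\phi(t)=\frac{\phi(t)-\phi(a)}{\phi(b)-\phi(a)}-\frac{t-a}{b-a},\qquad
\Delta_I\phi(t)=\frac1{|I|}\Big(\phi(t)-\phi(a)-\frac{t-a}{b-a}\big(\phi(b)-\phi(a)\big)\Big).
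\]
Put $\alpha(I)=|I|^{-1/2}\osc_I\lambda$. The interval with the same center as $I$ and length $L|I|$ is denoted by $LI$.

\begin{prop}\label{p:linear}
Let $0<\eps<1$. There is $C=C(\sigma,c,\eps)$ such that, for all $I$ and all $t\in I$,
\[
\Big|D_I\Gamma(t)+\frac i2\Delta_IH(t)\Big|\le C\,\mathcal E(I),\qquad
\mathcal E(I):=\sum_{k\ge0}2^{-k(1-\eps)}\alpha(2^kI)^{2-\eps}.
\]
\end{prop}

By translation of time and scaling, assume that $I=[0,1]$. We have
\begin{equation}\label{e:DH}
\Delta_IH=\lim_{r\to-\infty}\Delta_IH_r,\qquad H_r(t)=\int_r^t\frac{\lambda(v)}{\sqrt{t-v}}\,dv .
\end{equation}
The limit is unchanged when a constant is added to $\lambda$, because $\Delta_I\sqrt{\,\cdot-r}\to0$. So we use \eqref{e:DH} and normalize $\lambda(-1)=0$. Since $\Delta_I(\cdot-v)^{-1/2}=O(|v|^{-5/2})$ as $v\to-\infty$, we get
\begin{equation}\label{e:DHbound}
|\Delta_IH|\lesssim\|\lambda\|_{1/2}.
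\end{equation}
Also $|D_I\Gamma|\lesssim1$, by Remark \ref{r:qs}. Write
\[
Z_r(t)=Z_r^1(t),\qquad B_r(t)=2i\sqrt{t-r},\qquad a_k=\max_{0\le j\le k}2^{-j/2}\osc_{[-2^j,1]}\lambda .
\]
Then $a_k\le2\sigma$ and $a_k\lesssim\max_{0\le j\le k+2}\alpha(2^jI)$. It therefore suffices to prove the estimate with $\sum_k2^{-k(1-\eps)}a_k^{2-\eps}$ in place of $\mathcal E(I)$.

\subsection{The flow near the singularity}

Let $t\in I$ and $-1\le r\le t$. We claim that
\begin{equation}\label{e:ZB}
|Z_r(t)-B_r(t)|\lesssim\min\big(a_0,\sqrt{t-r}\big).
\end{equation}
The second bound follows from \eqref{e:sing}. The first is the comparison used in \cite{Wo,Tr}, which we recall. Let $Z$ and $B$ be the solutions for $\lambda$ and for $0$ with value $iy$ at time $t$. Then $E=Z+\lambda-B$ satisfies $\dot E=P(E-\lambda)$ with $P=2/(ZB)$. By Lemma \ref{l:cone}, $|P|\le-\sqrt{1+\theta^2}\re P$. Since $|\lambda|\le a_0$ on $[-1,1]$ and $E(t)=\lambda(t)$, it follows that $|E|\le\sqrt{1+\theta^2}\,a_0$. Now let $y\to0$.

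Equation \eqref{e:Z} implies
\begin{equation}\label{e:square}
\frac d{dr}(Z+\lambda)^2=4+\frac{4\lambda}Z .
\end{equation}
Integrate this over $[-1,t]$. By \eqref{e:sing} and \eqref{e:ZB}, $|1/Z_r-1/B_r|\lesssim a_0^{1-\eps}(t-r)^{\eps/2-1}$, so
\[
Z_{-1}(t)^2-B_{-1}(t)^2=\lambda(t)^2-4\int_{-1}^t\frac{\lambda(r)}{Z_r(t)}\,dr=2iH_{-1}(t)+O(a_0^{2-\eps}).
\]
Using \eqref{e:ZB} once more, we obtain, uniformly on $I$,
\begin{equation}\label{e:start}
2B_{-1}(Z_{-1}-B_{-1})=2iH_{-1}+O(a_0^{2-\eps}).
\end{equation}

\subsection{Large complex multiples of the driving function}

For $t\in I$, $r\le-1$ and $\zeta\in\C$, let $W_r(t)=W_r^\zeta(t)$ be the $\zeta\lambda$-solution with
\[
W_{-1}(t)=B_{-1}(t)+\zeta\big(Z_{-1}(t)-B_{-1}(t)\big).
\]
Thus $W^0=B$ and $W^1=Z$. On $[-2^k,-1]$ we have $|\lambda(r)|\le a_k\im B_r(t)$. Apply Lemma \ref{l:compare} to the $0$-solution $B$, with $\eta=\zeta\lambda$. If $\rho>0$ is small and $|\zeta|a_k<\rho$, then $W$ exists on $[-2^k,-1]$, is holomorphic in $\zeta$, and satisfies $|W-B|\le C\rho|B|$.

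For $t,t'\in I$, the difference $d=W_r(t)-W_r(t')$ satisfies
\[
\dot d=\frac{2d}{W_r(t)W_r(t')},\qquad\re\frac2{W_r(t)W_r(t')}\le-\frac{1-C\rho}{2(1+|r|)}.
\]
We can therefore fix $\rho=\rho(\sigma,c,\eps)$ so small that $|W_{-1}(1)-W_{-1}(0)|\ge1/2$ and
\begin{equation}\label{e:diff}
|W_r(t)-W_r(t')|\lesssim|r|^{-1/2+\eps}.
\end{equation}
Fix $t\in I$ and put
\[
R_r(\zeta)=\frac{W_r(t)-W_r(0)}{W_r(1)-W_r(0)} .
\]
The denominator never vanishes, because it solves a linear equation. By \eqref{e:diff},
\[
|\dot R_r|=|R_r|\,\frac{2|W_r(1)-W_r(t)|}{|W_r(0)W_r(t)W_r(1)|}\lesssim|R_r|\,|r|^{-2+\eps}.
\]
Hence $R_r$ is bounded. Let $q_0=R_{-1}$ and $q_k=R_{-2^k}-R_{-2^{k-1}}$ for $k\ge1$. Then $q_k$ is holomorphic on $\{|\zeta|a_k<\rho\}$, and $|q_k|\lesssim2^{-k(1-\eps)}$ there. Cauchy's estimates give
\begin{align}
|q_k(0)|+|q_k'(0)|&\lesssim2^{-k(1-\eps)}&&\text{for all }k,\label{e:C1}\\
|q_k(1)-q_k(0)-q_k'(0)|&\lesssim2^{-k(1-\eps)}a_k^2&&\text{if }a_k\le\rho/2.\label{e:C2}
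\end{align}

\subsection{Proof of Proposition \ref{p:linear}}

We first identify the terms of order zero and one. Clearly $\sum_kq_k(0)=\lim_{r\to-\infty}R_r(0)=t$. With $h_r=W_r+\zeta\lambda(r)$ we can write
\[
R_r(\zeta)=\frac{h_r(t)^2-h_r(0)^2}{h_r(1)^2-h_r(0)^2}\cdot\frac{h_r(1)+h_r(0)}{h_r(t)+h_r(0)} .
\]
As $r\to-\infty$, the second factor tends to $1$ uniformly for $|\zeta|<\rho/(2\sigma)$. Its derivative at $\zeta=0$ therefore tends to $0$. At $\zeta=0$ we have $h_r(t)^2=-4(t-r)$, so the derivative of the first factor is $-\frac14\Delta_IV_r(t)$, where $V_r=\partial_\zeta h_r^2|_{\zeta=0}$. By \eqref{e:square}, applied to $\zeta\lambda$, we have $\partial_rV_r=4\lambda(r)/B_r$. The value $V_{-1}$ is the left side of \eqref{e:start}. Hence $V_r=2iH_r+O(a_0^{2-\eps})$, uniformly in $r$, and
\begin{equation}\label{e:first}
\sum_kq_k'(0)=-\frac i2\Delta_IH(t)+O(a_0^{2-\eps}).
\end{equation}

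If $a_0>\rho/2$, the proposition holds because its left side is bounded. Otherwise let $n\ge1$ be the first index with $a_n>\rho/2$, or $n=\infty$ if there is none. Let $k<n$ and $r=-2^k$. On $I$ we have $\Gamma=f_r\circ Z_r$, with $f_r$ univalent in $\H$. By \eqref{e:sing} and \eqref{e:diff}, the set $Z_r(I)$ has hyperbolic diameter $O(2^{-k(1-\eps)})$. The Koebe distortion theorem gives
\[
t+D_I\Gamma(t)=R_r(1)+O(2^{-k(1-\eps)})=\sum_{j\le k}q_j(1)+O(2^{-k(1-\eps)}).
\]
Take $k=n-1$, or let $k\to\infty$ if $n=\infty$. By \eqref{e:C1}, \eqref{e:C2} and \eqref{e:first},
\[
\Big|D_I\Gamma(t)+\frac i2\Delta_IH(t)\Big|\lesssim a_0^{2-\eps}+\sum_{k<n}2^{-k(1-\eps)}a_k^2+2^{-n(1-\eps)} .
\]
The $a_k$ are bounded, and $a_n>\rho/2$ if $n<\infty$. So the right side is $\lesssim\sum_k2^{-k(1-\eps)}a_k^{2-\eps}$. \qed

\section{Driving functions of $p$-Weil--Petersson and Bishop--Jones curves}\label{s:classes}

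For a quasisymmetric embedding $\phi:\R\to\C$ put $\Omega_\phi(I)=\sup_I|D_I\phi|$, and put $\omega(I)=\sup_I|\Delta_IH|$. Proposition \ref{p:linear} relates $\Omega_\Gamma$ to $\omega$. It remains to relate $\omega$ to the conditions on $\lambda$, and $\Omega$ to the conditions on $\mu$.

\subsection{Functions of intervals}

Call a bounded function $\varphi\ge0$ of intervals \emph{tame} if $\varphi(I)\le C_L\varphi(I')$ whenever $I\subset I'$ and $|I'|\le L|I|$. The function $\Omega_\phi$ is tame, since it is comparable to the uniform distance on $I$ from $\phi$ to the complex affine maps, divided by $\diam\phi(I)$. If $\|\lambda\|_{1/2}<\infty$, then $\alpha$ and $\omega$ are tame as well; see \eqref{e:DHbound}, which does not use (Q). With sums over dyadic intervals $I$, define spaces $\ell^p$ and $\Car$ by
\[
\|\varphi\|_p^p=\sum_I\varphi(3I)^p,\qquad\|\varphi\|_\Car^2=\sup_{I_0}\frac1{|I_0|}\sum_{I\subset I_0}\varphi(3I)^2|I| .
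\]
Put $S_b\varphi(I)=\sum_{k\ge0}2^{-kb}\varphi(2^kI)$, so that $\mathcal E=S_{1-\eps}(\alpha^{2-\eps})$. We use two properties of tame functions.

\begin{enumerate}[(T1)]
\item $S_b$ is bounded on $\ell^p$ if $bp>1$, and on $\Car$ if $b>0$. Indeed, counting intervals gives $\|\varphi(2^k\cdot)\|_p\lesssim2^{k/p}\|\varphi\|_p$ and $\|\varphi(2^k\cdot)\|_\Car^2\lesssim(1+k)\|\varphi\|_\Car^2$.

\item Let $\tau$ be an increasing quasisymmetric homeomorphism of $\R$. If $\varphi\in\ell^p$, then $\varphi\circ\tau^{-1}\in\ell^p$. If $\tau$ is locally absolutely continuous with $\tau'\in A_\infty$, the same holds for $\Car$.
\end{enumerate}

To see (T2), assign to each dyadic $I$ a dyadic $J$ such that $3J$ contains $\tau^{-1}(3I)$ and has comparable length. Each $J$ is used a bounded number of times, and $|I|\asymp|\tau(J)|$. This settles $\ell^p$. For $\Car$, the John--Nirenberg inequality bounds all moments of $\sum_{J\subset J_0}\varphi(3J)^2\mathbf 1_J$ on $J_0$. The reverse H\"older inequality for $\tau'$ then gives $\sum_{J\subset J_0}\varphi(3J)^2|\tau(J)|\lesssim|\tau(J_0)|$, as required.

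\begin{lemma}\label{l:spaces}
Let $\lambda$ be continuous and vanish on $(-\infty,0]$.
\begin{enumerate}[(i)]
\item For $1<p<\infty$, \eqref{e:Bp} holds if and only if $\|\lambda\|_{1/2}<\infty$ and $\omega\in\ell^p$. In that case $\alpha\in\ell^q$ whenever $q\ge p$ and $q>2$.
\item $\|\lambda\|_*<\infty$ if and only if $\|\lambda\|_{1/2}<\infty$ and $\omega\in\Car$. Moreover,
\[
\|\lambda\|_{1/2}+\|\omega\|_\Car+\|\alpha^{3/2}\|_\Car^{2/3}\lesssim\|\lambda\|_* .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
We use the following standard facts.
\begin{enumerate}[(a)]
\item Let $1/p<s<n$. The seminorm of $\phi$ in $\dot B^s_{p,p}(\R)$ is comparable to the $\ell^p$ norm, over dyadic $I$, of $|I|^{1/p-s}\inf_P\sup_{3I}|\phi-P|$, where $\deg P<n$. The spaces $\dot B^{1/2+1/p}_{p,p}$ increase with $p$, and $p=\infty$ gives the $1/2$-H\"older class. See \cite{D1,Tri}.
\item $\|\lambda\|_*\asymp\||D|^{1/2}\lambda\|_{\mathrm{BMO}}$ \cite{St}. Also $\|\omega\|_\Car\asymp\|H'\|_{\mathrm{BMO}}$, which is the localized form of Dorronsoro's theorem \cite{D2} in dimension one.
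\item The map $\lambda\mapsto H$ is $|D|^{-1/2}$ followed by an invertible linear combination of the identity and the Hilbert transform. So it is an isomorphism from $\dot B^s_{p,p}$ onto $\dot B^{s+1/2}_{p,p}$, and $\|H'\|_{\mathrm{BMO}}\asymp\||D|^{1/2}\lambda\|_{\mathrm{BMO}}$.
\end{enumerate}
Polynomials cause no ambiguity, since $\lambda$ and $H$ vanish on a half-line. For (i), apply (a) to $H$ with $s=1+1/p$ and $n=2$, and to $\lambda$ with exponent $q$, $s=1/2+1/q$ and $n=1$.

For (ii), only the bounds on $\alpha$ remain. Let $\alpha_2(J)^2=|J|^{-3}\int_J\int_J|\lambda(t)-\lambda(s)|^2\,ds\,dt$. From the definitions, $\sup\alpha_2+\|\alpha_2\|_\Car\lesssim\|\lambda\|_*$. Telescoping the averages of $\lambda$ gives
\[
\alpha(3I)\lesssim\sum_{j\ge0}2^{-j/2}\max\big\{\alpha_2(3J):J\subset3I\text{ dyadic},\ |J|=2^{-j}|I|\big\}.
\]
Thus $\|\lambda\|_{1/2}\lesssim\|\lambda\|_*$. By H\"older's inequality,
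\[
\alpha(3I)^3|I|\lesssim\|\lambda\|_*\sum_{J\subset3I}\Big(\frac{|J|}{|I|}\Big)^{1/4}\alpha_2(3J)^2|J| .
\]
Summing over $I\subset I_0$ gives $\|\alpha^{3/2}\|^2_\Car\lesssim\|\lambda\|_*^3$.
\end{proof}

\subsection{From the dilatation to the driving function}

The next lemma is classical; compare \cite{ReS}. We include a short proof.

\begin{lemma}\label{l:four}
Let $F$ be a $K$-quasiconformal homeomorphism of $\C$ with dilatation $\mu$. If $x$ lies in the middle third of $J=[a,b]$, then
\[
|D_JF(x)|\le C(K)\int_\C\frac{|J|\,|\mu(z)|}{|z-a||z-x||z-b|}\,dA(z).
\]
\end{lemma}

\begin{proof}
Assume that $J=[0,1]$, and let $k=(K-1)/(K+1)$. The double cover of the sphere branched at $0,x,1,\infty$ is a torus $\C/\Lambda$. Its normalized flat area is comparable to the pullback of $dA/|z(z-x)(z-1)|$. The map $F$ lifts to a map onto the torus branched at the image points. On the universal cover, and up to a constant factor, the lift is $w+\nu\bar w+P(w)$, where $\nu$ is a constant and $P$ is $\Lambda$-periodic. If $\tilde\mu$ is its dilatation, then
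\[
\nu+P_{\bar w}=\tilde\mu(1+P_w).
\]
On the torus, $P_w$ and $P_{\bar w}$ have mean zero and equal $L^2$ norms. Taking $L^2$ norms gives $|\nu|\le k$ and $\|P_w\|_2\le\|\tilde\mu\|_2/(1-k)$. Taking means then gives
\[
|\nu|\le\|\tilde\mu\|_1+\|\tilde\mu\|_2^2/(1-k)\le\|\tilde\mu\|_1/(1-k).
\]
The cross-ratio $x+D_JF(x)$ is the elliptic modular function of the period ratio of the image torus. It is therefore a holomorphic function of $\nu\in\D$, equal to $x$ at $\nu=0$. This function is Lipschitz on $|\nu|\le k$, uniformly for $x\in[1/3,2/3]$.
\end{proof}

\begin{lemma}\label{l:mu}
Let $\gamma$ be a quasislit, let $F$ and $\xi$ be as in Section \ref{s:nec}, and put $\tau=\xi^{-1}$.
\begin{enumerate}[(i)]
\item If $\mu$ satisfies the first condition in \eqref{e:classes} with $1<p<\infty$, then $\Omega_F\in\ell^p$, and $\alpha\circ\tau\in\ell^q$ whenever $q\ge p$ and $q>2$.
\item If $\mu$ satisfies the second condition, then $\Omega_F$ and $(\alpha\circ\tau)^{3/2}$ belong to $\Car$.
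\end{enumerate}
\end{lemma}

\begin{proof}
For $\beta\in\{1,3/2\}$ define the tame function
\[
N_\beta(J)=\sup_{x\in J}|J|^{\beta-2}\int_{B(J)}\frac{|\mu(z)|}{|z-x|^\beta}\,dA(z).
\]
We claim that
\begin{equation}\label{e:N}
\Omega_F\lesssim S_1N_1,\qquad\alpha\circ\tau\lesssim S_{1/2}N_{3/2}.
\end{equation}
For the first bound, note that $\Omega_F(J)\lesssim\sup_{x\in J}|D_{3J}F(x)|$. Apply Lemma \ref{l:four}, and split the plane into $B(8J)$ and the sets $B(2^{k+1}J)\setminus B(2^kJ)$, $k\ge3$.

For the second bound, let $I=\tau(J)$, and choose $s$ so that $\xi(s)$ is the left endpoint of $3J$. Let $X_\pm$ be as in \eqref{e:Xpm}, and put $M=(X_++X_-)/2$. For $r\in I$ we have $\xi(r)-\xi(s)\asymp|J|$. By Remark \ref{r:qs} and \eqref{e:width}, we also have $|X_\pm(r)|\asymp|I|^{1/2}$. Apply Lemma \ref{l:four} to $G_r$ at the three points $0$ and $\pm\sqrt{\xi(r)-\xi(s)}$. After the change of variable in \eqref{e:G}, it gives
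\[
\frac{|M(r)|}{|I|^{1/2}}\lesssim\int_\C\frac{|J|^{1/2}|\mu(z)|\,dA(z)}{|z-\xi(r)|^{3/2}|z-\xi(s)|}\lesssim S_{1/2}N_{3/2}(J),
\]
where the last step uses the same splitting. Since $(M+\lambda)'=2M/(X_+X_-)$, we have $\osc_I\lambda\lesssim\sup_I|M|$. This proves \eqref{e:N}.

If $u>1$, $\delta\ge0$ and $\delta>2-(2-\beta)u$, then H\"older's inequality gives
\[
N_\beta(J)^u\lesssim|J|^{\delta-2}\int_{B(J)}|\mu|^u|y|^{-\delta}\,dA .
\]
A point $x+iy$ lies in $B(3J)$ for boundedly many dyadic $J$ of each length, and only when $|J|\ge|y|/3$. In case (i), take $u=p$ and $\delta<2$ close to $2$. Summing over $J$ gives $N_\beta\in\ell^p\subset\ell^q$. In case (ii), take $\delta=3/4$ and $(\beta,u)=(1,2)$ or $(3/2,3)$. Multiplying by $|J|$ and summing gives $N_1\in\Car$ and $N_{3/2}^{3/2}\in\Car$. The lemma now follows from \eqref{e:N}, (T1) and the inequality $(S_{1/2}N)^{3/2}\lesssim S_{1/2}(N^{3/2})$.
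\end{proof}

\subsection{From the curve to the dilatation}

For $z=x+iy\notin\R$, put $I_z=[x-|y|,x+|y|]$.

\begin{lemma}\label{l:extend}
Let $\phi$ be the restriction to $\R$ of a $K$-quasiconformal homeomorphism of $\C$. Then $\phi$ has a quasiconformal extension whose dilatation satisfies $|\mu(z)|\le C\,\Omega_\phi(CI_z)$, where $C=C(K)$.
\end{lemma}

\begin{proof}
We work in $\H$; the lower half-plane is treated in the same way. The Beurling--Ahlfors operator
\[
T\phi(x+iy)=\frac12\int_0^1\big(\phi(x+uy)+\phi(x-uy)\big)\,du+i\int_0^1\big(\phi(x+uy)-\phi(x-uy)\big)\,du
\]
is linear and reproduces complex affine maps. Let $A_z$ be the complex affine map that agrees with $\phi$ at the endpoints of $I_z$. For a map $\Psi$ on $\H$ put
\[
e_\Psi(z)=\frac{|(\Psi-A_z)(z)|+y|\nabla(\Psi-A_z)(z)|}{y|A_z'|}.
\]
Differentiating the formula for $T$ gives $e_{T\phi}(z)\lesssim\Omega_\phi(I_z)$.

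Let $f$ map $\H$ conformally onto the domain to the left of $\phi(\R)$, with $f(\infty)=\infty$, and put $G=f\circ T(f^{-1}\circ\phi)$. By \cite{BA}, $G$ is a $C^1$ quasiconformal extension of $\phi$ to $\H$, with constant depending only on $K$. It does not depend on the choice of $f$, and $\dist(G(z),\phi(\R))\asymp y|A_z'|$.

For every $\eps>0$ there are $L\ge1$ and $\delta>0$, depending only on $\eps$ and $K$, such that
\begin{equation}\label{e:compact}
\Omega_\phi(LI_z)\le\delta\quad\Longrightarrow\quad e_G(z)\le\eps .
\end{equation}
If not, take counterexamples $\phi_n$ with $L=n$ and $\delta=e^{-n}$, normalized so that $z=i$ and $A_z$ is the identity. Since $\diam\phi_n[-n,n]\lesssim n^K$, the maps $\phi_n$ converge to the identity locally uniformly. Normalize $f_n$ to fix $\pm1$. By compactness of normalized $K$-quasiconformal maps, $f_n$ and $f_n^{-1}\circ\phi_n$ also converge to the identity locally uniformly. Then $G_n$ converges to the identity in $C^1$ near $i$, a contradiction.

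Let $\mathcal G=\{z\in\H:\Omega_\phi(10LI_z)\le\delta'\}$. If $\delta'$ is small, then \eqref{e:compact} and tameness give $e_G\le\eps$ and $e_{T\phi}\le\eps$ within hyperbolic distance $1$ of $\mathcal G$. Choose a locally Lipschitz $\chi:\H\to[0,1]$ with $y|\nabla\chi|\le2$, which equals $1$ within distance $1/2$ of $\mathcal G$ and vanishes beyond distance $1$. Set
\[
\Psi=\chi\,T\phi+(1-\chi)G .
\]
On the support of $\chi$ we have $e_\Psi\lesssim\eps$. For a small fixed $\eps$, the map $\Psi$ is therefore quasiregular, and $|\Psi-G|\le\frac12\dist(G,\phi(\R))$. Thus $\Psi$ is a proper map from $\H$ to $G(\H)$ with boundary values $\phi$. It has degree one, so it is a homeomorphism. The maps in the two half-planes fit together to a homeomorphism of $\C$, which is quasiconformal because lines are removable.

Near $\mathcal G$ we have $\Psi=T\phi$, so $|\mu(z)|\lesssim\Omega_\phi(I_z)$ there. Off $\mathcal G$ we have $|\mu(z)|\le1\le\Omega_\phi(10LI_z)/\delta'$.
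\end{proof}

\subsection{Proof of Theorem \ref{t:classes} and Corollary \ref{c:chord}}

In case (i), fix $\eps>0$ with $(1-\eps)p>1$, and put $q=(2-\eps)p$. Then $q>\max(p,2)$. In case (ii), take $\eps=1/2$. By (T1), we have in the two cases
\begin{equation}\label{e:E}
\alpha\in\ell^q\ \Longrightarrow\ \mathcal E\in\ell^p,\qquad\qquad\|\mathcal E\|_\Car\lesssim\|\alpha^{3/2}\|_\Car .
\end{equation}

\emph{Sufficiency.} We first show that \eqref{e:Bp} implies (Q). By Lemma \ref{l:spaces}, $\alpha\in\ell^q$. So there is $n$, independent of $s$ and $t$, such that $\alpha([t-2^{-k}(t-s),t])>1$ for at most $n$ values of $k\ge0$. Remark \ref{r:test} then gives (Q) with $c=2^{-n/2}$.

In both cases, therefore, $\|\lambda\|_{1/2}<\infty$ and (Q) holds, so $\lambda$ generates a quasislit. Proposition \ref{p:linear} gives
\begin{equation}\label{e:upper}
\Omega_\Gamma\lesssim\omega+\mathcal E .
\end{equation}
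By Lemma \ref{l:spaces} and \eqref{e:E}, $\Omega_\Gamma$ belongs to $\ell^p$, respectively to $\Car$. Remark \ref{r:qs} allows us to apply Lemma \ref{l:extend} to $\Gamma$. Summing over Whitney squares shows that the resulting extension of $\Gamma$ satisfies \eqref{e:classes}.

\emph{Necessity.} Let $F$ satisfy \eqref{e:classes}, and let $\xi$ and $\tau$ be as in Lemma \ref{l:mu}. By Theorem \ref{t:quasi}, $\|\lambda\|_{1/2}<\infty$ and (Q) holds. Since $\Gamma=F\circ\xi$, we have for $t\in I$ and $J=\xi(I)$
\[
D_I\Gamma(t)=D_JF(\xi(t))-D_J\tau(\xi(t)).
\]
The functions $H$ and $\tau$ are real. Taking imaginary and real parts in Proposition \ref{p:linear} therefore gives
\begin{equation}\label{e:lower}
\omega\lesssim\Omega_F\circ\xi+\mathcal E,\qquad\qquad\Omega_\tau\lesssim\Omega_F+\mathcal E\circ\tau .
\end{equation}
In case (i), Lemma \ref{l:mu} and (T2) give $\Omega_F\circ\xi\in\ell^p$ and $\alpha\in\ell^q$. By \eqref{e:E} and \eqref{e:lower}, $\omega\in\ell^p$. Lemma \ref{l:spaces} then yields \eqref{e:Bp}.

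In case (ii), we need $\tau'\in A_\infty$ before we can use (T2). Given $J$ and $k$, let $j\ge0$ be least with $\tau(2^jJ)\supset2^k\tau(J)$. By quasisymmetry these two intervals have comparable lengths, and $j\lesssim k+1$. It follows that $\mathcal E\circ\tau\lesssim S_b\big((\alpha\circ\tau)^{3/2}\big)$ for some $b>0$. By Lemma \ref{l:mu}, (T1) and \eqref{e:lower}, the functions $\Omega_F$, $\mathcal E\circ\tau$ and $\Omega_\tau$ all belong to $\Car$.

We now argue as in \cite{FKP}. Let $J^-$ be the left half of $J$, and put $\delta_J=2|\tau(J^-)|/|\tau(J)|-1$. Then $|\delta_J|\le2\Omega_\tau(J)$, and $\sup_J|\delta_J|<1$ by quasisymmetry. Let $w_n$ equal $|\tau(J)|/|J|$ on each dyadic $J$ of length $2^{-n}$. For every dyadic $J_0$,
\[
\frac1{|J_0|}\int_{J_0}\log w_n-\log\Big(\frac1{|J_0|}\int_{J_0}w_n\Big)=\frac1{2|J_0|}\sum_{J\subset J_0,\ |J|>2^{-n}}|J|\log(1-\delta_J^2)\ge-C .
\]
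So the $w_n$ are dyadic $A_\infty$ weights with uniform constants, and they satisfy a uniform dyadic reverse H\"older inequality. Letting $n\to\infty$ shows that $\tau$ is locally absolutely continuous and that $\tau'$ satisfies the same inequality. Since $\tau'$ is also doubling, $\tau'\in A_\infty$.

By (T2), $\Omega_F\circ\xi$ and $\mathcal E$ belong to $\Car$. Hence $\omega\in\Car$ by \eqref{e:lower}, and $\|\lambda\|_*<\infty$ by Lemma \ref{l:spaces}. This proves Theorem \ref{t:classes}.

The first part of Corollary \ref{c:chord} follows because chord-arc curves are Bishop--Jones curves. For the second, let $\|\lambda\|_*$ be small. Then $\|\lambda\|_{1/2}\le1$, and (Q) holds with $c=1$ by Remark \ref{r:test}. All constants in the proof of sufficiency are now absolute. So \eqref{e:upper}, \eqref{e:E} and Lemma \ref{l:spaces} give $\|\Omega_\Gamma\|_\Car\lesssim\|\lambda\|_*$. The extension from Lemma \ref{l:extend} has $\|\mu\|_\infty\lesssim\|\lambda\|_*$, and the supremum in \eqref{e:classes} is $\lesssim\|\lambda\|_*^2$. Semmes \cite{Se} proved that $F(\R)$ is a chord-arc curve when these two quantities are small enough. \qed

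\end{document}
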